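\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\tb}{\mathtt b}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{\bf Divergence of the Stokes expansion\\ for short-crested gravity waves}
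\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
Short-crested waves are the symmetric, doubly periodic, steady gravity waves of a three-dimensional fluid. In the 1980s Roberts, and Marchant and Roberts, predicted that harmonic resonances give their amplitude expansion a zero radius of convergence. We prove this for every finite depth outside a countable set and, at each such depth, for every angle outside a set of zero logarithmic capacity. For these parameters no analytic branch of such waves with fixed periods bifurcates from the flat surface. We first show that convergence on a set of positive capacity would free all the Taylor coefficients of poles on some interval, by solving the water waves equations at complex amplitudes. We then show that the poles are dense, by applying Ax's transcendence theorem to the top harmonics of the expansion.

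\tableofcontents

\section{Introduction}

A train of gravity waves that meets a vertical wall obliquely forms, with its reflection, a doubly periodic pattern which travels along the wall without changing shape. These \emph{short-crested}, or \emph{diamond}, waves are the simplest three-dimensional counterpart of Stokes waves. Since the work of Fuchs \cite{Fu} their free surface has been computed as a power series in the amplitude,
\begin{equation}\label{series}
\eta(x,y)=\e\cos x\cos y+\e^2\eta_2(x,y)+\e^3\eta_3(x,y)+\dots
\end{equation}
The coefficients depend on the depth $h$ and on the angle $2\theta$ between the two wave trains.

\begin{itemize}
\item {\sc Question:} \emph{Does the series \eqref{series} converge for small $\e$?}
\end{itemize}

For plane waves the answer is yes, by Levi-Civita \cite{LC} and Struik \cite{St}. We prove that in three dimensions it is almost always no.

\begin{theorem}\label{thm:main}
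For every depth $h\in(0,\infty)$ outside a countable set, the series \eqref{series} has zero radius of convergence for all $\theta\in(0,\pi/2)$ outside a set of zero logarithmic capacity. In particular it diverges for Lebesgue almost every $(\theta,h)$.
\end{theorem}

Theorem \ref{thm:main2} below is a more precise version. We first recall what is known.

The series was computed to third order by Hsu, Tsuchiya and Silvester \cite{HTS}. It was computed to high order by Roberts \cite{Ro} in deep water and by Marchant and Roberts \cite{MR} in finite depth. Its coefficients contain divisors which vanish when a harmonic of the pattern travels at the speed of the pattern itself. These \emph{harmonic resonances} occur at a dense set of parameters, and this led to the following prediction in \cite{Ro,MR}.

\begin{itemize}
\item \underline{Roberts' conjecture}: the series \eqref{series} has everywhere zero radius of convergence.
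\end{itemize}

The rigorous theory has concerned existence. With surface tension there are no small divisors. Doubly periodic waves were then constructed by Reeder and Shinbrot \cite{RS} and Craig and Nicholls \cite{CN1}, see also the recent paper \cite{BBM}, and in the non-resonant case they are analytic in the amplitude \cite{NR}. Without surface tension the expansion has remained formal, as Craig and Nicholls stress in \cite{CN2}. Pure gravity waves were obtained by Plotnikov \cite{Pl} in finite depth under a rationality condition. In deep water Iooss and Plotnikov \cite{IP1,IP2} constructed them by a Nash--Moser scheme, which in the symmetric case gives almost every angle and a set of amplitudes of density one at zero. For time quasi-periodic waves see Feola, Montalto and Terracina \cite{FMT}. These results do not decide whether \eqref{series} converges. The corresponding question for plane standing waves is discussed by Amick and Toland \cite{AT} and studied numerically by Abassi and Wilkening \cite{AW}.

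Two difficulties separate the density of the resonances from a proof of divergence.
\begin{itemize}
\item[(1)] Even a dense set of true poles directly yields divergence only on a residual set of parameters, which may have measure zero. At typical parameters the divisors are only polynomially small, and many series with such divisors converge.
\item[(2)] A vanishing divisor produces a pole only if its numerator does not vanish too. This must be checked at arbitrarily high order, where no closed formula is available.
\end{itemize}

\subsection{Main result}

Let $\lambda=(\theta,h)\in\Pi:=(0,\pi/2)\times(0,\infty)$ and
\[
P:=\cos\theta,\qquad Q:=\sin\theta,\qquad T:=\tanh h .
\]
We choose units in which the two wave trains have wave vectors $(P,\pm Q)$ and frequency $1$, so that the gravity $g$ becomes an unknown. The wave is a $2\pi$-periodic function of $x=PX+t$ and $y=QY$, and the horizontal gradient is $\nabla=(P\pa_x,Q\pa_y)$. In the Zakharov--Craig--Sulem form \cite{CS} the equations for the elevation $\eta$ and the surface potential $\psi$ are
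\begin{equation}\label{WW}
\begin{aligned}
F_1&:=\eta_x-G\psi=0,\\
F_2&:=\psi_x+g\eta+\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)B^2-\tb=0,
\end{aligned}
\qquad B:=\frac{G\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2}.
\end{equation}
Here $\tb$ is the Bernoulli constant and $G\psi=G(\eta)\psi=(\Phi_z-\nabla\eta\cdot\nabla\Phi)|_{z=\eta}$, where $\Phi$ is harmonic in $-h<z<\eta$, equals $\psi$ on the surface and has $\Phi_z=0$ on the bottom. We require $\eta$ to be even in $x$ and $y$, $\psi$ to be odd in $x$ and even in $y$, and
\begin{equation}\label{norm}
\av{\eta}=0,\qquad 4\av{\eta\cos x\cos y}=\e,
\end{equation}
where $\av{\cdot}$ is the mean over the torus. For $k=(m,n)\in\mathbb Z^2$ set
\[
\kappa_k:=\sqrt{P^2m^2+Q^2n^2},\qquad \tau_k:=\kappa_k\tanh(h\kappa_k),\qquad d_k:=\tau_k/T-m^2 .
\]
We call $\lambda$ \emph{resonant} if $d_k=0$ for some $k\ne(\pm1,\pm1)$ with $m\neq0$. At a non-resonant $\lambda$ the problem \eqref{WW}--\eqref{norm} has a unique formal solution, whose first component is \eqref{series} (Lemma \ref{lem:formal}). Its \emph{convergence set} is
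\[
\cC:=\Big\{\lambda\in\Pi\ \text{non-resonant}:\ \limsup_{j\to\infty}\|\eta_j\|_{L^2}^{1/j}<\infty\Big\}.
\]
By a \emph{line} we mean a subset of $\Pi$ of the form $\{h=\text{const}\}$ or $\{\theta=\text{const}\}$.

\begin{theorem}[\bf Divergence]\label{thm:main2}
For all but countably many lines $\ell$ the following holds.
\begin{itemize}
\item[i)] The poles of the Fourier coefficients of the $\eta_j$, regarded as functions on $\ell$, are dense in $\ell$.
\item[ii)] The set $\cC\cap\ell$ has zero logarithmic capacity.
\end{itemize}
\end{theorem}

\begin{cor}[\bf No analytic branch]\label{cor}
For Lebesgue almost every $\lambda\in\Pi$, and more precisely for every non-resonant $\lambda\notin\cC$, there is no real analytic curve $s\mapsto(\eta,\psi,g,\tb)\in H^4\times H^4\times\R^2$ of solutions of \eqref{WW}, with the above parities and $\av\eta=0$, such that $\eta=s\cos x\cos y+O(s^2)$ and $\psi=O(s)$.
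\end{cor}

We add three comments.
\begin{enumerate}
\item {\bf Size of the exceptional set.} Sets of zero logarithmic capacity, also called polar sets, have Hausdorff dimension zero. No Diophantine condition is used.
\item {\bf Choice of the amplitude.} By Corollary \ref{cor}, expanding in the wave height or in another analytic parameter does not restore convergence. As in \cite{Ro,MR}, the period lattice and the mean depth are held fixed along the branch.
\item {\bf What remains open.} We do not prove that $\cC$ is empty, and the exceptional lines are not explicit. Infinite depth is not covered: there the resonances are isolated algebraic points, and the argument of Section \ref{sec:nondeg} does not apply.
\end{enumerate}

\subsection{Ideas of proof}

\noindent{\bf (1) From convergence to absence of poles.}
For small amplitudes, and in suitable coordinates, the linearized operator has symbol approximately $-m^2+\Lambda|n|$, where $\Lambda=Q/T+c\,\e^2+O(\e^3)$. These coordinates are a complex version of those of Iooss and Plotnikov \cite{IP1}. If the series converges we may take $\e^2$ \emph{imaginary}. Then $\Lambda$ is not real and the small divisors disappear, so that the solution continues holomorphically in $\lambda$. If there is convergence on a set of positive capacity, a separate analyticity argument of Hartogs--Siciak type \cite{Si} carries this holomorphy back to $\e=0$. All Taylor coefficients are then holomorphic in one fixed disc.

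Potential theory was applied to divergence problems by Ilyashenko \cite{Il} and P\'erez-Marco \cite{PM}, for series whose coefficients are polynomials in the parameter. Here the coefficients have poles, and the waves of complex amplitude take the place of the bound on the degrees.

\smallskip
\noindent{\bf (2) The resonances do not cancel.}
The mode $(m,n)$ with $|m|\le n$ first appears at order $\e^n$, and these top coefficients obey a closed recursion. This is the maximal harmonics principle that Berti, Corsi, Maspero and Ventura \cite{BCMV} use for plane Stokes waves. We follow a resonance along its curve in the parameter plane. By a theorem of Ax \cite{Ax}, the functions $\tanh(h\kappa_k)$ of the lower modes are essentially algebraically independent on this curve. Hence the contribution of one chain of three-wave interactions cannot be cancelled by the others.

\smallskip
Section \ref{sec:red} reduces the main results to two theorems. Section \ref{sec:formal} studies the formal recursion. Sections \ref{sec:complex} and \ref{sec:cont} carry out step (1), and Section \ref{sec:nondeg} carries out step (2).

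\smallskip
\noindent{\bf Notation.}
We write $e_k=e^{i(mx+ny)}$ and $|k|=|m|+|n|$. The labels $ee,oe,eo,oo$ give the parity of a function in its first and second variable. For complex vectors $|\xi|^2$ means $\xi\cdot\xi$.

\section{Short-crested waves and harmonic resonances}\label{sec:red}

Every line contains at most countably many resonant points. Indeed, let $m\ne0$ and suppose that the analytic function $d_k$ vanishes on a whole line. If $h$ is constant on the line, then so is $\kappa_k$, hence $|m|=|n|$. Since $\tanh(|m|h)<|m|T$ for $|m|\geq2$, this forces $|m|=1$. If $\theta$ is constant, the limits $h\to0,\infty$ give $\kappa_k^2=\kappa_k=m^2$, and again $|m|=|n|=1$.

\begin{lemma}[\bf Stokes expansion]\label{lem:formal}
For non-resonant $\lambda$, problem \eqref{WW}--\eqref{norm} has a unique formal solution
$(\eta,\psi,\tb)=\sum_{j\ge1}\e^j(\eta_j,\psi_j,\tb_j)$, $g=\sum_{j\ge0}\e^jg_j$. It is real, and
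\[
g_0=1/T,\qquad \eta_1=\cos x\cos y,\qquad \psi_1=-g_0\sin x\cos y,\qquad g_j=0\ \text{ for odd } j.
\]
The functions $\eta_j,\psi_j$ contain only modes with $|m|,|n|\le j$ and $m\equiv n\equiv j \pmod 2$. All coefficients are meromorphic in $\lambda$ near $\Pi$ and holomorphic at non-resonant points.
\end{lemma}

We write $\eta_j=\sum_k\eta_{j,k}e_k$. The two halves of the proof are as follows.

\begin{theorem}[\bf Continuation]\label{thm:cont}
There is a real analytic function $c\not\equiv0$ on $\Pi$ with the following property. If $c$ does not vanish identically on a line $\ell$ and $\cC\cap\ell$ is not polar, then $\ell$ contains an open interval in which no $\eta_{j,k}|_\ell$ has a pole.
\end{theorem}

\begin{theorem}[\bf Non-degeneracy]\label{thm:poles}
There is a countable set $\mathcal N\subset\Pi$ such that, on every line $\ell$ disjoint from $\mathcal N$, the poles of the functions $\eta_{n,(m,n)}|_\ell$ are dense.
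\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:main2} and Corollary \ref{cor}]
Only countably many lines meet $\mathcal N$, and by analyticity $c$ vanishes identically on only countably many lines. On any other line Theorem \ref{thm:poles} gives i), and Theorem \ref{thm:cont} then gives ii). Countable sets are polar and $\cC$ is a Borel set, so Theorem \ref{thm:main} follows, its last assertion by Fubini's theorem.

A curve as in Corollary \ref{cor} can be parametrized analytically by $\e=4\av{\eta\cos x\cos y}$. Since $G(\eta)$ is analytic in $\eta$ \cite{CN1}, the Taylor series of the curve is a formal solution. It is therefore the one of Lemma \ref{lem:formal}, and $\lambda\in\cC$.
\end{proof}

\section{The expansion at arbitrary order}\label{sec:formal}

A formal series $\psi$ with trigonometric polynomial coefficients can be written in a unique way as $\psi=\Phi|_{z=\eta}$, with
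\[
\Phi=\sum_{j\geq 1}\sum_k\e^jf_{j,k}\,e_k\Big(\cosh\kappa_kz+\tau_k\frac{\sinh\kappa_kz}{\kappa_k}\Big).
\]
Then $G\psi=(\Phi_z-\nabla\eta\cdot\nabla\Phi)|_{z=\eta}$ as formal series \cite{CS}. Thus \eqref{WW} is equivalent to
\begin{equation}\label{rec}
im\,\eta_{j,k}-\tau_kf_{j,k}=\cK_{j,k},\qquad im\,f_{j,k}+g_0\eta_{j,k}=\cB_{j,k},
\end{equation}
where the right sides are the coefficients of $\e^je_k$ in
\begin{align*}
\cK&=(\Phi_z-\nabla\Phi\cdot\nabla\eta)|_{z=\eta}-\Phi_z|_{z=0},\\
\cB&=\Phi_x|_{z=0}-\big(\Phi_x+\tfrac12|\nabla\Phi|^2+\tfrac12\Phi_z^2\big)\big|_{z=\eta}-(g-g_0)\eta+\tb .
\end{align*}
For $g_0=1/T$, and with $N_{j,k}:=im\cB_{j,k}-g_0\cK_{j,k}$, system \eqref{rec} reads
\begin{equation}\label{solve}
d_kf_{j,k}=N_{j,k},\qquad \eta_{j,k}=T(\cB_{j,k}-imf_{j,k}),\qquad\text{whence}\qquad \tau_kf_{j,k}=T(N_{j,k}+m^2f_{j,k}).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:formal}]
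At order one, \eqref{norm} forces $g_0=1/T$, and non-resonance then gives $\eta_1$ and $\psi_1$. At order $j\ge2$ the right sides of \eqref{rec} are known, except for the terms $\tb_j-g_{j-1}\eta_1$. There are three cases.
\begin{itemize}
\item If $m=0$, then $f_{j,k}=\cK_{j,k}=0$ by parity. The second equation gives $\eta_{j,k}$, or $\tb_j$ when $k=0$.
\item If $k=(\pm1,\pm1)$, then $\eta_{j,k}=0$ by \eqref{norm}. The condition $N_{j,k}=0$, which by parity is the same for the four modes, gives $g_{j-1}$. Then \eqref{rec} gives $f_{j,k}$.
\item For all other modes $d_k\ne0$ and we use \eqref{solve}.
\end{itemize}
The statements on the modes and on odd $j$ follow by induction, because orders and modes add in products. Each coefficient is a polynomial in $P^2$, $T^{\pm1}$ and finitely many $\tau_k$ and $1/d_k$, which gives the last assertion.
\end{proof}

The next lemma isolates the effect of one multiplier $\tau_k$ on the following order. For $k=(m,n)$ and $k'=(m',n')$ define
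\[
\cV(k,k'):=2(m+m')(P^2mm'+Q^2nn')+m\kappa_{k'}^2+m'\kappa_k^2-T^2mm'(m+m')(m^2+mm'+m'^2).
\]
Looking at the coefficient of $T^2$ we see that
\begin{equation}\label{Vnonzero}
\cV(k,k')\ \text{ is a non-zero polynomial in }(P^2,T)\text{ whenever }mm'(m+m')\neq0 .
\end{equation}

\begin{lemma}[\bf One interaction]\label{lem:step}
Let $j\ge2$, let $k\neq(\pm1,\pm1)$ have $m\ne0$, and let $k'$ be one of $(\pm1,\pm1)$. Then
\begin{equation}\label{step}
N_{j+1,k+k'}=i\,\cV(k,k')\,f_{1,k'}\,\frac{N_{j,k}}{d_k}+N',
\end{equation}
where $N'$ and $N_{j,k}$ are polynomials in $P^2$, $T^{\pm1}$, the $g_l$, and the quantities $\eta_{l,k''}$, $f_{l,k''}$, $\tau_{k''}f_{l,k''}$ with $l\le j$ and $(l,k'')\ne(j,k)$. Moreover
\begin{equation}\label{N20}
N_{2,(2,0)}=i\,\cV\big((1,1),(1,-1)\big)f_{1,(1,1)}f_{1,(1,-1)} .
\end{equation}
\end{lemma}

\begin{proof}
The coefficients of order $j$ enter at order $j+1$ only through the quadratic terms
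\begin{equation}\label{quad}
\eta\Phi_{zz}-\nabla\Phi\cdot\nabla\eta\ \text{ in }\cK,\qquad
-\eta\Phi_{xz}-\tfrac12|\nabla\Phi|^2-\tfrac12\Phi_z^2\ \text{ in }\cB\qquad(z=0),
\end{equation}
where they multiply coefficients of order one. Put $U_k:=(1,Tm^2,-iTm)e_k$. By \eqref{solve}, the $(j,k)$ component of $(\Phi,\Phi_z,\eta)|_{z=0}$ is
\[
\frac{N_{j,k}}{d_k}\,U_k+T(0,N_{j,k},\cB_{j,k})e_k ,
\]
while its $(1,k')$ component is $f_{1,k'}U_{k'}$. Write $\Gamma=P^2mm'+Q^2nn'$. The cross terms of $U_k$ and $U_{k'}$ in \eqref{quad} are
\[
-iT\big[m\kappa_{k'}^2+m'\kappa_k^2+(m+m')\Gamma\big]\qquad\text{and}\qquad \Gamma-T^2mm'(m^2+mm'+m'^2).
\]
Their contribution to $i(m+m')\cB-g_0\cK$ is $i\cV(k,k')$. This gives both formulas.
\end{proof}

\section{Waves of complex amplitude}\label{sec:complex}

For $\sigma,r\ge0$ let $W^r_\sigma$ be the Banach algebra of periodic functions $u=\sum u_ke_k$ with
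\[
\|u\|_{\sigma,r}:=\sum_k(1+|k|)^re^{\sigma|k|}|u_k|<\infty .
\]
We shall use the Cauchy estimate $\|u\|_{\sigma-\delta,r+1}\le C\delta^{-1}\|u\|_{\sigma,r}$ for $0<\delta\le\min(1,\sigma)$.

\subsection{Adapted coordinates}

We parametrize the horizontal plane by $(x,y)=\chi(\alpha,\beta)$, with $\chi-\mathrm{id}$ periodic, and set $J=\det\pa\chi$. Functions and operators keep their names when pulled back by $\chi$. Thus $\nabla$ has coefficients rational in $\pa\chi$, and $G$ depends on $(\eta,\chi,\lambda)$. Norms, means and Fourier modes of pulled-back objects refer to $(\alpha,\beta)$. For a function $\zeta$ close to $y$, let
\[
\varpi(\zeta):=\big[(1+|\nabla\eta|^2)|\nabla\zeta|^2-(\nabla\eta\cdot\nabla\zeta)^2\big]^{1/2},
\]
with the root close to $Q$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}[\bf Dirichlet--Neumann operator]\label{lem:DN}
Let $\lambda_0\in\Pi$ and $r\geq0$. There are $\rho,C>0$ such that, for every $\sigma\ge0$, the operator $G:W^{r+1}_\sigma\to W^r_\sigma$ extends holomorphically, with norm at most $C$, to complex data with
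\[
\|\eta\|_{\sigma,r+4}+\|\chi-\mathrm{id}\|_{\sigma,r+4}+|\lambda-\lambda_0|<\rho .
\]
For such data and all $k=(m,n)$,
\begin{equation}\label{symbol}
\big\|Ge_k-\varpi(\beta)|n|e_k\big\|_{\sigma,0}\le C(1+|m|)e^{\sigma|k|}.
\end{equation}
\end{lemma}

In particular \eqref{WW} makes sense for small complex data. Identities that hold for real data, such as invariance under changes of variables, persist for complex data by analytic continuation.

\begin{lemma}\label{lem:all}
If $\lambda_0\in\cC$, then for all $\sigma,r$ the series for $(\eta,\psi,g,\tb)$ converges in $(W^r_\sigma)^2\times\C^2$ for small complex $\e$, and its sum solves \eqref{WW}--\eqref{norm}.
\end{lemma}

\begin{proof}
The modes of $\eta_j$ satisfy $|k|\le 2j$, so $\|\eta_j\|_{\sigma,r}\le C_{\sigma,r}^j$. On functions of parity $oe$ the operator $G(\eta)$ is invertible for small $\eta$. Hence $\psi=G^{-1}\eta_x$ is holomorphic in $\e$. The modes $(0,0)$ and $(1,1)$ of $F_2=0$ show that $\tb$ and $\e g$ are holomorphic too.
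\end{proof}

Introduce the surface velocity, the material derivative and the Taylor coefficient,
\[
V:=\nabla\psi-B\nabla\eta,\qquad \cD:=\pa_x+V\cdot\nabla,\qquad \fa:=g+\cD B .
\]

\begin{lemma}\label{lem:coord}
Let $\lambda_0\in\cC$. For small complex $\e$ there are a number $\Lambda$ and coordinates $(\alpha,\beta)$, of parities $oe$ and $eo$, such that
\begin{equation}\label{gauge}
\cD\beta=0,\qquad \fa\,\varpi(\beta)=\Lambda\,(\cD\alpha)^2 .
\end{equation}
The pulled-back functions $\eta,\psi,\chi-\mathrm{id}\in W^6_1$ are holomorphic in $\e$ and vanish at $\e=0$. Their terms of order $\e$ contain only the modes $(\pm1,\pm1)$. Finally $\Lambda$ is holomorphic in $\e$, and
\begin{equation}\label{Lambda}
\Lambda=\Lambda_0+c(\lambda_0)\e^2+O(\e^3),\qquad \Lambda_0:=Q/T,
\end{equation}
where $c:\Pi\to\R$ is real analytic and not identically zero.
\end{lemma}

\begin{proof}
{\bf Step 1: construction.} By Lemmas \ref{lem:DN} and \ref{lem:all}, the functions $\eta,V,\fa$ are holomorphic for $|\operatorname{Im}x|,|\operatorname{Im}y|<4$. All the maps below are $O(\e)$-close to the identity, so composing and inverting them costs only $O(\e)$ of this width.

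Write $\cD=\cD^x\pa_x+\cD^y\pa_y$. Here $\cD^x=1+O(\e)$ has parity $ee$ and $\cD^y=O(\e)$ has parity $oo$. The streamlines $y=\Upsilon(x,\zeta)$ solve
\begin{equation}\label{stream}
\pa_x\Upsilon=(\cD^y/\cD^x)(x,\Upsilon),\qquad \Upsilon(0,\zeta)=\zeta .
\end{equation}
They are even in $x$, so $\Upsilon(\pi,\zeta)=\Upsilon(-\pi,\zeta)$ and they are periodic. Inverting in $\zeta$ gives a function $\zeta(x,y)$ with $\cD\zeta=0$. Let $S=(\fa\,\varpi(\zeta))^{1/2}$ and, integrating in $x$ along the streamlines, define
\[
I(\zeta)=\frac1{2\pi}\int_0^{2\pi}\!\frac{S\,dx}{\cD^x},\qquad
\frac1\Lambda=\frac1{2\pi}\int_0^{2\pi}\!\frac{d\zeta}{I^2},\qquad
\alpha=\frac1I\int_0^x\frac{S\,dx}{\cD^x},\qquad
\beta=\Lambda\int_0^\zeta\frac{d\zeta}{I^2}.
\]
Then $\alpha-x$ and $\beta-y$ are periodic, $\cD\alpha=S/I$ and $\varpi(\beta)=\Lambda I^{-2}\varpi(\zeta)$. This proves \eqref{gauge}.

\smallskip\noindent
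{\bf Step 2: first order.} By \eqref{gauge},
\begin{equation}\label{logL}
\log\Lambda=\log\fa+\log\varpi(\beta)-2\log\cD\alpha .
\end{equation}
At order $\e$ we have $B_1=\pa_x\eta_1$ and
\[
\pa_x\beta_1=-Q^2\pa_y\psi_1,\qquad
\Lambda_1/\Lambda_0=T\pa_xB_1+\pa_y\beta_1-2\pa_x(\alpha_1+P^2\psi_1).
\]
Averaging the second equation over the torus gives $\Lambda_1=0$. Averaging it in $x$ shows that the $x$-average of $\beta_1$, which is odd in $y$, vanishes. Hence $\beta_1$ and $\alpha_1$ are multiples of $\cos x\sin y$ and $\sin x\cos y$, with coefficients polynomial in $P,Q,T^{\pm1}$.

\smallskip\noindent
{\bf Step 3: second order.} Average \eqref{logL} in $(x,y)$ at order $\e^2$. The second order coefficients appear only through $g_2/g_0$ and through derivatives of periodic functions. Therefore
\[
c=Qg_2+\text{a polynomial in }P,Q^{\pm1},T^{\pm1}.
\]
The only divisors in $g_2$ are $d_{(2,2)}$, which is rational in $T$, and $d_{(2,0)}$. Both are negative on $\Pi$, so $c$ is real analytic on all of $\Pi$. Now $g_2$ is determined by $N_{3,(1,1)}=0$. Apply \eqref{step} with $k=(2,0)$ and $k'=(-1,1)$, together with \eqref{N20} and \eqref{Vnonzero}. This gives $g_2=r_1+r_2/d_{(2,0)}$, with $r_1,r_2$ rational in $(P^2,T)$ and $r_2\neq0$. If $c\equiv0$, then $\tanh(2Ph)$ would be a rational function of $P,Q,T$. This is false, because it is not $i\pi$-periodic in $h$ unless $2P$ is an integer.
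\end{proof}

\subsection{The linearized operator}

Fix $\lambda_0\in\cC$ with $c:=c(\lambda_0)\ne0$, and a small amplitude
\begin{equation}\label{estar}
\e_*=|\e_*|e^{i\pi/4}\ne0 .
\end{equation}
Let $\chi_*=(x_*,y_*)$ be the parametrization given by Lemma \ref{lem:coord} at $\e_*$, and let $u_*=(\eta_*,\psi_*,y_*,g_*,\tb_*)$ be the pulled-back wave. For $\mu=(\lambda,\e)\in\C^3$ near $\mu_*=(\lambda_0,\e_*)$ we look for $u=(\eta,\psi,y,g,\tb)$, with $\chi=(x_*,y)$, such that
\[
\cF(u,\mu):=\big(F_1,\ F_2,\ F_3,\ \av{J\eta},\ 4\av{J\eta\cos x\cos y}-\e\big)=0,\qquad F_3:=\cD\beta .
\]
The third equation says that the curves $\beta=\text{const}$ remain streamlines. We write $\cD=w\pa_\alpha+F_3\pa_\beta$.

Let $X_\sigma\subset(W^6_\sigma)^3\times\C^2$ be the space of variations $v=(\dot\eta,\dot\psi,\dot y,\dot g,\dot\tb)$ with parities $ee,oe,eo$ and with $\dot y(0,\beta)=0$. Let $Y_\sigma\subset(W^0_\sigma)^3\times\C^2$ be the subspace with parities $oe,ee,oo$. By Lemma \ref{lem:DN} with $r=2$, the map $\cF$ is holomorphic and bounded from a ball around $u_*$ in $u_*+X_\sigma$ to $Y_\sigma$. So are the maps that give $B,V,w\in W^2_\sigma$ and $\fa\in W^1_\sigma$. Here and below all radii and bounds are uniform in $\sigma\in[0,1]$.

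To differentiate $\cF$, let
\[
Z=J^{-1}\dot y\,(x_\alpha\pa_\beta-x_\beta\pa_\alpha),\qquad \hat\eta=\dot\eta-Z\eta,\qquad \varphi=\dot\psi-Z\psi-B\hat\eta .
\]
Since $Z\chi=(0,\dot y)$, the variation $v$ is the sum of two parts.
\begin{itemize}
\item The first is an infinitesimal change of variables along $Z$. It changes $F_1,F_2$ by $ZF_1,ZF_2$, changes $\cD$ by $[Z,\cD]$, and leaves the two means unchanged.
\item The second is the variation $(\hat\eta,\varphi+B\hat\eta,\dot g,\dot\tb)$ at fixed $\chi$. We denote by $\hat V$ the resulting variation of $V$.
\end{itemize}
For the second part we use the shape derivative formula $d_\eta(G\psi)[\hat\eta]=-G(B\hat\eta)-\dv(V\hat\eta)$ of Lannes \cite{La}. It gives the variations
\[
\hat F_1=\pa_x\hat\eta+\dv(V\hat\eta)-G\varphi,\qquad
\hat F_2=B\hat F_1+\cD\varphi+\fa\hat\eta+\eta\dot g-\dot\tb .
\]
Moreover $\pa_x\hat\eta+\dv(V\hat\eta)=J^{-1}[\pa_\alpha(Jw\hat\eta)+\pa_\beta(JF_3\hat\eta)]$.

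Let $\cL=\cL(u,\mu)$ be obtained from $D_u\cF$ by dropping the terms that contain $F_1,F_2,F_3$ or their first derivatives as a factor. Then
\begin{equation}\label{quaderr}
\|(D_u\cF-\cL)v\|_{Y_{\sigma-\delta}}\le C\delta^{-1}\|\cF(u,\mu)\|_{Y_\sigma}\|v\|_{X_\sigma},
\end{equation}
and the equation $\cL v=(f_1,\dots,f_5)$ reads
\begin{gather}
J^{-1}\pa_\alpha(Jw\hat\eta)-G\varphi=f_1,\qquad
w\pa_\alpha\varphi+\fa\hat\eta+\eta\dot g-\dot\tb=f_2-Bf_1,\label{L12}\\
\hat V\cdot\nabla\beta-w\,\pa_\alpha(J^{-1}x_\alpha\dot y)=f_3,\label{L3}\\
\av{J\hat\eta}=f_4,\qquad 4\av{J\hat\eta\cos x\cos y}=f_5 .\label{L45}
\end{gather}
Set $\gamma=\e\dot g$ and $H=\fa^{-1}(\dot\tb-\gamma\eta/\e-w\pa_\alpha\varphi)$, so that $\hat\eta=H+\fa^{-1}(f_2-Bf_1)$. Solving \eqref{L12} and \eqref{L45} then amounts to inverting
\[
\cM(\varphi,\gamma,\dot\tb):=\Big(\frac{\fa}{w^2}\big[G\varphi-J^{-1}\pa_\alpha(JwH)\big],\ \av{JH},\ 4\av{JH\cos x\cos y}\Big).
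\]
Let $\cZ^0,\cZ^1,\cZ^2$ be the spaces of triples formed by a function $\varphi$ of parity $oe$ and two numbers, where $\varphi$ is normed by $\sum_k w_ke^{\sigma|k|}|\varphi_k|$ with weights $w_k=1$, $|m|$, $m^2+|n|$ respectively. Only modes with $m\ne0$ occur.

\begin{lemma}[\bf Invertibility]\label{lem:inv}
If $\e_*$ in \eqref{estar} is small enough, then $\cM(u_*,\mu_*):\cZ^2\to\cZ^0$ is invertible, uniformly in $\sigma\in[0,1]$.
\end{lemma}

\begin{proof}
{\bf Step 1: splitting.} Let $\cM_\e$ be the operator associated with the wave and the coordinates of Lemma \ref{lem:coord} at amplitude $\e$. It is holomorphic at $\e=0$, where it equals
\[
\cM_0(\varphi,\gamma,\dot\tb)=\Big(\sum_kd_k\varphi_ke_k-\gamma\sin\alpha\cos\beta,\ \ T\dot\tb,\ \ -T\gamma-4T\av{\varphi\sin\alpha\cos\beta}\Big).
\]
On the three-dimensional block spanned by $\sin\alpha\cos\beta$ and the two numbers, $\cM_0$ is invertible. Write
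\[
\cM_\e=\Delta_\e+R(\e),\qquad \Delta_\e:=\cM_0+(\Lambda-\Lambda_0)|D_\beta| ,
\]
where $|D_\beta|$ multiplies $\varphi_k$ by $|n|$ and annihilates the two numbers. By \eqref{gauge}, the part of $\cM_\e$ that maps functions to functions is
\[
\pa_\alpha^2+\Lambda|D_\beta|+\frac{\fa}{w^2}\big(G-\varpi(\beta)|D_\beta|\big)+\pa_\alpha\log\Big(\frac{Jw^2}{\fa}\Big)\,\pa_\alpha .
\]
So by \eqref{symbol} the operator $R(\e):\cZ^1\to\cZ^0$ is bounded and holomorphic in $\e$. Hence $R(\e)=\e R_1+O(\e^2)$ in this norm.

The displayed operator depends on $(\eta,\psi,\chi-\mathrm{id})$ in a translation covariant way, and the first order terms of these functions have only the modes $(\pm1,\pm1)$. Therefore the function component of $R_1$ sends the mode $(m,n)$ to the modes $(m\pm1,n\pm1)$.

\smallskip\noindent
{\bf Step 2: the divisors.} Off the three-dimensional block, $\Delta_\e$ is diagonal, with entries $d_k(\e)=d_k+(\Lambda-\Lambda_0)|n|$. Let $\e$ be small with argument $\pi/4$. Then $c\e^2$ is imaginary and \eqref{Lambda} gives
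\begin{equation}\label{lower}
|d_k(\e)|\ge\tfrac12\big(|d_k|+|c||\e|^2|n|\big).
\end{equation}
Call $k$ \emph{singular} if $|m|\ge M$ and $|d_k|\le|m|/2$. For a large fixed $M$ we have three facts.
\begin{itemize}
\item[(a)] If $k$ is singular, the modes $k'=(m\pm1,n\pm1)$ are not. Indeed $\tau_k$ is Lipschitz in $k$, so $|d_{k'}-d_k|\ge2|m|-C$.
\item[(b)] If $k\ne(\pm1,\pm1)$ is not singular, then $|d_k|\ge|m|/C$. For $|m|<M$ this follows from non-resonance, because $d_k\to\infty$ as $|n|\to\infty$.
\item[(c)] If $k$ is singular, then $|n|\ge m^2/C$. So by \eqref{lower}
\[
\frac{|\e|^2|m|}{|d_k(\e)|}\le\min\Big(\frac{2|\e|^2|m|}{|d_k|},\frac C{|m|}\Big).
\]
\end{itemize}
For each $m$ there are finitely many singular modes, and each has $d_k\ne0$. Thus (c) implies
\[
\omega:=|\e|^2\Big(1+\sup_{k\ \rm singular}\frac{|m|}{|d_k(\e)|}\Big)\longrightarrow0\qquad\text{as }\e\to0 .
\]

\smallskip\noindent
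{\bf Step 3: a weighted Neumann series.} Split $f\in\cZ^0$ as $f'+f''$, where $f''$ carries the singular modes and $f'$ carries everything else. By (b) and the definition of $\omega$,
\[
\|\Delta_\e^{-1}f'\|_{\cZ^1}\le C\|f'\|,\qquad \|\Delta_\e^{-1}f''\|_{\cZ^1}\le\omega|\e|^{-2}\|f''\| .
\]
Use the equivalent norm $\|f\|_*=\|f'\|+\sqrt\omega\,|\e|^{-1}\|f''\|$, and note that $\sqrt\omega\ge|\e|$. Since $R(\e)=O(\e)$,
\[
\|R(\e)\Delta_\e^{-1}f'\|_*\le C\sqrt\omega\,\|f'\| .
\]
By (a), $R_1\Delta_\e^{-1}f''$ has no singular modes. Hence
\[
\|R(\e)\Delta_\e^{-1}f''\|_*\le C\Big(|\e|+|\e|^2\frac{\sqrt\omega}{|\e|}\Big)\frac{\omega}{|\e|^2}\|f''\|\le C\sqrt\omega\,\|f''\|_* .
\]
So $\mathrm{Id}+R(\e)\Delta_\e^{-1}$ is invertible on $\cZ^0$ for small $\e$. Finally, for fixed $\e$, \eqref{lower} and non-resonance give $|d_k(\e)|\ge(m^2+|n|)/C_\e$. Thus $\Delta_\e:\cZ^2\to\cZ^0$ is an isomorphism, and so is $\cM_\e$.
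\end{proof}

\subsection{Holomorphic dependence on the parameters}

From now on $\e_*$ is fixed, and constants may depend on it.

\begin{prop}\label{prop:IFT}
There is a holomorphic map $\mu\mapsto u(\mu)\in u_*+X_{1/2}$, defined near $\mu_*$ in $\C^3$, with $u(\mu_*)=u_*$ and $\cF(u(\mu),\mu)=0$. Near $(u_*,\mu_*)$ in $(u_*+X_{1/2})\times\C^3$ the map $\cF$ has no other zeros.
\end{prop}

\begin{proof}
The operator $\cM(u,\mu):\cZ^2\to\cZ^0$ is holomorphic and bounded in $(u,\mu)$. By Lemma \ref{lem:inv} it has a uniformly bounded inverse when $\|u-u_*\|_{X_\sigma}+|\mu-\mu_*|$ is small. This determines $\varphi,\dot g,\dot\tb$, and then $\hat\eta$ and $\hat V$. The function $(\hat V\cdot\nabla\beta-f_3)/w$ is odd in $\alpha$, so \eqref{L3} has exactly one periodic solution with $\dot y(0,\beta)=0$. We then recover $\dot\eta$ and $\dot\psi$.

These steps lose a fixed number of derivatives. So $\cL$ has a two-sided inverse $\cS(u,\mu)$, holomorphic in $(u,\mu)$, and for some fixed $q$
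\begin{equation}\label{S}
\|\cS f\|_{X_{\sigma-\delta}}\le C\delta^{-q}\|f\|_{Y_\sigma}.
\end{equation}

We now apply Newton's method with approximate inverse, as in \cite{Ze}. Let
\[
u_0=u_*,\qquad u_{j+1}=u_j-\cS(u_j,\mu)\cF(u_j,\mu),\qquad \sigma_j=\tfrac12+2^{-j-1},\qquad E_j=\|\cF(u_j,\mu)\|_{Y_{\sigma_j}} .
\]
By \eqref{S}, \eqref{quaderr} and Taylor's formula,
\[
\|u_{j+1}-u_j\|_{X_{\sigma_{j+1}}}\le C^{j+1}E_j,\qquad E_{j+1}\le C^{j+1}E_j^2,\qquad E_0\le C|\mu-\mu_*| .
\]
Hence $C^{j+2}E_j\le(C^2E_0)^{2^j}$. For $\mu$ near $\mu_*$ the iterates stay within $O(|\mu-\mu_*|)$ of $u_*$ and converge uniformly in $X_{1/2}$. The limit is a holomorphic family of solutions.

Let $u$ and $u+v$ be two nearby solutions with the same $\mu$. By \eqref{quaderr} we have $\cL v=D_u\cF\,v=O(\|v\|^2)$. So \eqref{S} gives $\|v\|_{X_{\sigma-\delta}}\le C\delta^{-q}\|v\|_{X_\sigma}^2$. Iterating with $\sigma$ decreasing from $1/2$ to $1/4$ shows that $v=0$ if $\|v\|_{X_{1/2}}$ is small.
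\end{proof}

\section{Continuation of the Taylor coefficients}\label{sec:cont}

This section proves Theorem \ref{thm:cont}, with the function $c$ of Lemma \ref{lem:coord}. We use three facts from potential theory \cite{Ra}: a countable union of Borel polar sets is polar; the irregular boundary points of a domain form a polar set (Kellogg's theorem); and the two-constants theorem.

\smallskip\noindent
{\bf Step 1: uniform convergence.} Discard from $\cC\cap\ell$ the countably many zeros of $c$. By Lemma \ref{lem:all}, what remains is the union over $L\in\mathbb N$ of its Borel subsets on which
\[
\|\eta_j\|_{L^2}+\|\psi_j\|_{L^2}+|g_j|+|\tb_j|\le L^j\qquad\text{for all }j\ge1 .
\]
One of these subsets contains a non-polar compact set $E$. Choose $\lambda_0\in E$ such that every neighborhood of $\lambda_0$ meets $E$ in a non-polar set.

For some $r_0>0$ the series converge in $(W_4^{10})^2\times\C^2$, uniformly for $\lambda\in E$ and $|\e|\le r_0$. Their coefficients are continuous on $E$, so the sums $\eta^\mu,\psi^\mu,g^\mu,\tb^\mu$ are continuous in $\mu=(\lambda,\e)$. Apply Proposition \ref{prop:IFT} with $|\e_*|<r_0/4$.

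\smallskip\noindent
{\bf Step 2: identification of the solutions.} For $\lambda\in E$ and $\mu$ near $\mu_*$, let $\Upsilon^\mu$ solve \eqref{stream} for the wave $(\eta^\mu,\psi^\mu)$, and put
\[
y^\mu(\alpha,\beta):=\Upsilon^\mu\big(x_*(\alpha,\beta),y_*(0,\beta)\big).
\]
Since $x_*(0,\beta)=0$, we have $y^\mu(0,\beta)=y_*(0,\beta)$ and $y^{\mu_*}=y_*$. Pulling the wave back by $(x_*,y^\mu)$ gives a zero of $\cF(\cdot,\mu)$ in $u_*+X_{1/2}$, which tends to $u_*$ as $\mu\to\mu_*$. By uniqueness it equals $u(\mu)$ for $\mu$ near $\mu_*$.

Evaluate the functional $\av{J\eta\,e^{-i(mx+ny)}}$ on $u(\mu)$ and call the result $\mathfrak m_k(\lambda,\e)$. We have obtained a disc $U$ around $\lambda_0$ in the complexification of $\ell$, and a number $0<\delta<r_0/2$, both independent of $k$, such that:
\begin{itemize}
\item $\mathfrak m_k$ is holomorphic and bounded on $U\times\{|\e-\e_*|<\delta\}$;
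\item for $\lambda\in E\cap U$ it equals $\sum_j\eta_{j,k}(\lambda)\e^j$, and so extends boundedly to $|\e|<r_0$.
\end{itemize}

\smallskip\noindent
{\bf Step 3: back to $\e=0$.} Write $\mathfrak m_k=\sum_l s_{l}(\lambda)(\e-\e_*)^l$, and let $E'\subset E\cap U$ be compact and non-polar. By Cauchy's inequalities,
\[
|s_l|\le C_k\,\delta^{-l}\ \text{ on }U,\qquad |s_l|\le C_k\,(3r_0/4)^{-l}\ \text{ on }E'.
\]
Let $\Omega$ be the harmonic measure of $\pa U$ in the domain $U\setminus E'$, extended by $0$ on $E'$. The two-constants theorem gives
\[
|s_l|\le C_k\big[\delta^{\Omega}(3r_0/4)^{1-\Omega}\big]^{-l}\quad\text{on }U .
\]
By Kellogg's theorem there is a non-isolated point $\lambda_1\in E'$ at which $\Omega$ tends to $0$. Hence $|s_l|\le C_k(r_0/2)^{-l}$ on a disc $U'$ around $\lambda_1$ that does not depend on $k$.

So $\mathfrak m_k$ extends holomorphically to $U'\times\{|\e-\e_*|<r_0/2\}$, which contains $U'\times\{0\}$. The holomorphic function $\pa_\e^j\mathfrak m_k(\lambda,0)/j!$ agrees with $\eta_{j,k}$ on $E'\cap U'$, and therefore on the interval $U'\cap\ell$. No $\eta_{j,k}$ has a pole in this interval. \qed

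\section{Non-degeneracy of the harmonic resonances}\label{sec:nondeg}

This section proves Theorem \ref{thm:poles}. For integers $a,b\ge0$ write
\[
[a,b]:=a(1,1)+b(-1,1)=(a-b,a+b),
\]
and say that $[a',b']$ is \emph{below} $[a,b]$ if $a'\le a$, $b'\le b$ and the two modes differ. The \emph{top coefficients} $\eta_k,f_k,N_k$ of the mode $k=[a,b]$ are those of order $j=a+b$.

By Lemma \ref{lem:formal}, a product has $n$ equal to its order only if every factor does. So the top coefficient $N_k$ involves only top coefficients of modes below $k$, and none of $g_2,g_4,\dots$ This is the analogue of the reduction to maximal harmonics in \cite[Section 3]{BCMV}. With $p=P^2$ we have
\begin{equation}\label{kab}
\kappa_{[a,b]}^2=(a+b)^2-4ab\,p .
\end{equation}

\subsection{Algebraic independence on a resonance curve}

Fix a mode
\begin{equation}\label{nu}
\nu=(m,n)=[a,b],\qquad a\text{ prime},\qquad 1\le b\le a-2 .
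\end{equation}
For $h>0$ let $\kappa(h)>0$ solve $\kappa\tanh(h\kappa)=m^2\tanh h$. This function is analytic and takes values in $(m,m^2)$. It tends to $m$ as $h\to0$ and to $m^2$ as $h\to\infty$. The equation $d_\nu=0$ is equivalent to
\[
p=p(h):=\frac{n^2-\kappa(h)^2}{n^2-m^2}<1 .
\]
The function $p(h)$ is not constant, and $p(h)\to1$ as $h\to0$. We substitute it for $p$ in all formulas, also where it is negative. By \eqref{kab}, the $\kappa_{[a',b']}$ and $\tau_{[a',b']}$ become analytic functions of $h\in(0,\infty)$.

Let $\kappa^{(1)},\dots,\kappa^{(L)}$ be the functions $\kappa_{[a',b']}$ with $a',b'$ coprime and $1\le b'\le a'\le a$, numbered so that $\kappa^{(L)}=\kappa_\nu$. Put $t_l=\tanh(h\kappa^{(l)})$. We use the following result.

\medskip\noindent
{\bf Theorem} (Ax \cite[Theorem 3]{Ax}). \emph{Let $z_1,\dots,z_q$ be analytic functions on an interval, such that no non-trivial rational linear combination of them is constant. Then the field $\C(z_1,\dots,z_q,e^{z_1},\dots,e^{z_q})$ has transcendence degree at least $q+1$ over $\C$.}

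\begin{lemma}\label{lem:indep}
The functions $p,T,t_1,\dots,t_{L-1}$ of $h$ are algebraically independent over $\C$.
\end{lemma}

\begin{proof}
Suppose that $h(r_0+\sum_lr_l\kappa^{(l)})$ is constant, with rational $r_l$. Letting $h\to0$ shows that the constant is zero. Thus $r_0+\sum_lr_l\kappa^{(l)}=0$ on an interval of values of $p$. By \eqref{kab}, the $\kappa^{(l)}$ are square roots of linear functions of $p$, with pairwise distinct zeros $(a'+b')^2/(4a'b')$. Analytic continuation around each zero shows that all the $r_l$ vanish.

Ax's theorem therefore applies to $h,h\kappa^{(1)},\dots,h\kappa^{(L)}$, and gives a field of transcendence degree at least $L+2$. Since $\kappa^{(L)}t_L=m^2T$, every element of this field is algebraic over $\C(h,p,T,t_1,\dots,t_{L-1})$. These $L+2$ generators must then be algebraically independent.
\end{proof}

Let $k=[a',b']\ne0$ be below $\nu$. If $a'b'=0$, then $\kappa_k$ is an integer and $\tau_k\in\C(T)$. Moreover $d_k<0$ unless $a'+b'=1$.

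If $a'b'\ne0$, then $\kappa_k$ is an integer multiple of exactly one $\kappa^{(l)}$. We call $l$ the \emph{class} of $k$. Two modes have the same class exactly when their ratios $a'/b'$ are equal or reciprocal. Since $a$ is prime and $b<a$, no mode below $\nu$ has class $L$. So $\tau_k/\kappa_k$ is a non-constant rational function of some $t_l$ with $l<L$, and $d_k\not\equiv0$ by Lemma \ref{lem:indep}.

It follows that $N_\nu$ and all top coefficients below $\nu$ are well defined meromorphic functions of $h\in(0,\infty)$.

\subsection{The resonant coefficient does not vanish}

\begin{prop}\label{prop:N}
For $\nu$ as in \eqref{nu}, the function $N_\nu$ is not identically zero on the curve $p=p(h)$.
\end{prop}

\begin{proof}
We show by induction that $N_k\not\equiv0$ along the chain
\[
[2,1],\ [3,1],\ \dots,\ [a,1],\ [a,2],\ \dots,\ [a,b].
\]

\noindent{\sc First mode.} Let $f_\pm=f_{(\pm1,1)}=\pm i/(4T)$. The top coefficients of $[2,0]$ are rational in $T$ and do not involve $p$. By parity and \eqref{quad},
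\[
f_{[1,1]}=0,\qquad \eta_{[1,1]}=Tf_+f_-(1-2p+T^2).
\]
Hence $N_{[2,1]}$ is a polynomial in $p$ with coefficients in $\C(T)$. Each term of $\cK$ and $\cB$ contains at most one scalar product of horizontal gradients. So $p^2$ arises only from the term $-\nabla\Phi\cdot\nabla\eta$ of $\cK$, with $\Phi$ in the mode $[1,0]$ and $\eta$ in the mode $[1,1]$. This term equals $(2-2p)f_+\eta_{[1,1]}$. The coefficient of $p^2$ in $N_{[2,1]}$ is thus $-4f_+^2f_-\neq0$, and $N_{[2,1]}\not\equiv0$ by Lemma \ref{lem:indep}.

\smallskip\noindent{\sc Inductive step.} Let $k$ and $k^+=k+(\pm1,1)$ be consecutive modes of the chain, with $N_k\not\equiv0$. Let $l<L$ be the class of $k$, so that $\tau_k=\kappa_kt_l$. No other mode below $k^+$ has class $l$:
\begin{itemize}
\item If $k=[a',1]$ and $k^+=[a'+1,1]$, the only modes below $k^+$ that have a class are the $[a'',1]$, and their classes are distinct.
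\item If $k=[a,b']$ and $k^+=[a,b'+1]$, a mode $[a'',b'']$ of class $l$ has $a''$ or $b''$ divisible by the prime $a$. Below $k^+$ we have $b''<a$ and $a''\le a$, which leaves only $k$.
\end{itemize}
Let $\mathbb K$ be the field of meromorphic functions on $(0,\infty)$ that are algebraic over $\C(p,T,\ t_{l'}:l'\ne l,L)$. The top coefficients and the multipliers of all modes below $k^+$, other than $k$, lie in $\mathbb K$. By Lemma \ref{lem:step},
\[
N_{k^+}=i\,\cV(k,k^+-k)\,f_\pm\,\frac{N_k}{d_k}+N',\qquad N_k,\ N'\in\mathbb K .
\]
The first components of $k$ and $k^+$ are positive, so $\cV\not\equiv0$ by \eqref{Vnonzero} and Lemma \ref{lem:indep}. If $N_{k^+}$ vanished identically, then $d_k$, and with it $t_l$, would belong to $\mathbb K$. This contradicts Lemma \ref{lem:indep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
For each $\nu$ as in \eqref{nu}, consider the points of $\Pi$ on the curve $d_\nu=0$ at which $N_\nu=0$, or at which $d_k=0$ for some $k=[a',b']$ below $\nu$ with $a'+b'\ge2$. By Proposition \ref{prop:N} and the discussion before it, these points correspond to a discrete set of values of $h$. Let $\mathcal N$ be the countable set of all such points, over all $\nu$.

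Let $\ell$ be a line disjoint from $\mathcal N$, and let $I\subset\ell$ be a non-trivial compact interval. The function $\Lambda_0=\sin\theta\coth h$ is strictly monotone on $\ell$. Choose $\Lambda_*$ strictly between its values at the endpoints of $I$. For a large prime $a$, take $m=\lfloor\sqrt{2a\Lambda_*}\rfloor$ and $b=a-m$, so that $n=2a-m$. As $a\to\infty$,
\[
m^2/n\to\Lambda_*,\qquad \kappa_\nu/n\to Q,\qquad d_\nu/n\to\Lambda_0-\Lambda_*,
\]
uniformly on $I$. So for large $a$ the divisor $d_\nu$ changes sign, and vanishes at some $\lambda\in I$. Since $\lambda\notin\mathcal N$, the functions $\cB_{n,\nu}$ and $N_\nu$ are holomorphic at $\lambda$, and $N_\nu(\lambda)\ne0$. By \eqref{solve},
\[
\eta_{n,\nu}=T\Big(\cB_{n,\nu}-im\,\frac{N_\nu}{d_\nu}\Big)
\]
has a pole at $\lambda$.
\end{proof}

\appendix

\section{The Dirichlet--Neumann operator on complex surfaces}\label{app}

We prove Lemma \ref{lem:DN}.

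\smallskip\noindent
{\bf Step 1: holomorphy.} Parametrize the fluid by $\xi=(\alpha,\beta,s)$, with $s\in[-1,0]$ and $z=sh+(1+s)\eta$. Let $\pa$ be the gradient in $\xi$ and $\nabla_3=(\nabla,\pa_z)$. The Laplace equation and the operator $G$ become
\[
\pa\cdot(A\pa\Phi)=0,\qquad G\psi=J^{-1}(A\pa\Phi)^s\big|_{s=0},\qquad A^{ij}=J(h+\eta)\,\nabla_3\xi^i\cdot\nabla_3\xi^j .
\]
Here $\nabla_3s=(-(1+s)\nabla\eta,1)/(h+\eta)$. So $A$ is a quadratic polynomial in $s$, whose coefficients lie in $W^{r+3}_\sigma$ and are holomorphic in the data. It is $O(\rho)$-close to the real positive matrix $A_0=\operatorname{diag}(hP^2,hQ^2,1/h)|_{\lambda=\lambda_0}$.

Consider more generally the problem
\begin{equation}\label{BVP}
\pa\cdot(A\pa\Phi+v)=0,\qquad \Phi|_{s=0}=\psi,\qquad (A\pa\Phi+v)^s\big|_{s=-1}=0,
\end{equation}
with the norm $|v|_r=\sum_k(1+|k|)^{r+1/2}e^{\sigma|k|}\|v_k\|_{L^2(-1,0)}$. We claim that it has a unique weak solution, and that
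\begin{equation}\label{ell}
|\pa\Phi|_r+\big\|(A\pa\Phi+v)^s|_{s=0}\big\|_{\sigma,r}\le C\big(\|\psi\|_{\sigma,r+1}+|v|_r\big).
\end{equation}
For $A=A_0$ the modes decouple. Lift $\psi_ke_k$ to $\psi_ke_ke^{(1+|k|)s}$. The energy estimate for each mode then gives the bound on $\pa\Phi$. The weights are submultiplicative, so $A-A_0$ has norm $O(\rho)$ for $|\cdot|_r$. A Neumann series therefore solves \eqref{BVP} for general $A$, holomorphically in the data. Finally, testing the equation with $e_{-k}e^{(1+|k|)s}$ bounds the $k$-th coefficient of the flux by $C(1+|k|)^{1/2}\|(A\pa\Phi+v)_k\|_{L^2}$. This proves \eqref{ell} and the first assertion of the lemma. No constant depends on $\sigma$.

\smallskip\noindent
{\bf Step 2: proof of \eqref{symbol}.} For $|n|\le|m|$ the estimate follows from Step 1. Let $|n|>|m|$. At $s=0$ we have $A^{ss}A^{\beta\beta}-(A^{\beta s})^2=J^2\varpi(\beta)^2$. So the function
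\[
\varrho(\alpha,\beta):=\frac{J\varpi(\beta)-i\sgn(n)A^{\beta s}}{A^{ss}}\Big|_{s=0}
\]
satisfies
\begin{equation}\label{root}
A^{ss}\varrho^2+2i\sgn(n)A^{\beta s}\varrho-A^{\beta\beta}=0\qquad\text{at }s=0 .
\end{equation}
It is $O(\rho)$-close in $W^3_\sigma$ to the constant $\varrho_0=hQ|_{\lambda=\lambda_0}>0$. Let $\Phi^0=e_ke^{|n|\varrho s}$. Its flux at the surface is
\begin{equation}\label{flux0}
(A\pa\Phi^0)^s|_{s=0}=\big(J\varpi(\beta)|n|+imA^{\alpha s}\big)e_k .
\end{equation}

By \eqref{root}, the term of size $n^2$ in $\pa\cdot(A\pa\Phi^0)$ carries a factor $s$. Hence $\pa\cdot(A\pa\Phi^0)/\Phi^0$ is $|n|(1+|m|)$ times a polynomial of bounded degree in $|n|s$, whose coefficients are bounded in $W^1_\sigma$. Expand $e^{|n|(\varrho-\varrho_0)s}$ in its Taylor series and use $t^le^{-\varrho_0t/2}/l!\le(2/\varrho_0)^l$ for $t\geq0$. For small $\rho$ this gives
\[
\pa\cdot(A\pa\Phi^0)=e_k\sum_lq_l(\alpha,\beta)\,r_l(s),\qquad
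\sum_l\|q_l\|_{\sigma,1}\le C,\qquad |r_l(s)|\le|n|(1+|m|)e^{-\varrho_0|ns|/4}.
\]
In the same way, the flux of $\Phi^0$ at the bottom is $e_k$ times a function of norm $O(e^{-\varrho_0|n|/4})$ in $W^1_\sigma$.

Thus $\Phi^0$ solves \eqref{BVP} with $\psi=e_k$ and with the vertical field
\[
v^s=-(A\pa\Phi^0)^s|_{s=-1}-\int_{-1}^s\pa\cdot(A\pa\Phi^0)\,ds' .
\]
This field has an expansion of the same kind, with $(1+|m|)$ in place of $|n|(1+|m|)$. Since $1+|k|\le3|n|$,
\[
|v|_0+\big\|v^s|_{s=0}\big\|_{\sigma,0}\le C(1+|m|)e^{\sigma|k|}.
\]
The difference between $\Phi^0$ and the true potential with boundary value $e_k$ solves \eqref{BVP} with $\psi=0$ and the same $v$. Now \eqref{ell} with $r=0$, together with \eqref{flux0}, gives \eqref{symbol}. \qed

\end{document}
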